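# Weight–monodromy, semisimplicity and independence of $\ell$ for the unipotent fundamental groupoid of an arbitrary variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Betts and Litt proved weight–monodromy and Frobenius semisimplicity for the unipotent fundamental groupoid of a smooth variety over a $p$-adic field. We remove the smoothness hypothesis. We also prove that the whole groupoid, with its Weil–Deligne action and weight filtration, is independent of $\ell$, including $\ell=p$, naturally in the variety. This proves the strongest form of the Chiarellotto–Lazda conjecture on unipotent fundamental groups over $p$-adic fields.

## 1. Introduction

### Notation

Let $K$ be a finite extension of $\mathbb Q_p$, with algebraic closure $\bar K$, and let $k=\bar{\mathbb F}_p$. A *variety* is a separated scheme of finite type. Let $\mathcal W$ be the Weil group of $\mathbb Q_p$. An element $w\in\mathcal W$ acts on $k$ by $x\mapsto x^{p^{\deg w}}$.

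A *coefficient system* $\lambda$ is a prime $\ell$ with an embedding into $\mathbb C$ of $\mathbb Q_\ell$, or of $\mathbb Q_p^{\rm nr}$ if $\ell=p$. Let $D_\lambda=D_{\rm pst}\otimes\mathbb C$ be Fontaine's exact tensor functor from $\ell$-adic Galois representations, de Rham if $\ell=p$, to complex Weil–Deligne (WD) representations [BL, §2].

For a variety $X/\bar K$ and $x,y\in X(\bar K)$, put
$$\Pi_{\ell,n}(X;x,y)=\big(\mathbb Z_\ell[[\pi_1^{\ell}(X;x,y)]]/I^{n+1}\big)\otimes\mathbb Q_\ell,\qquad \Pi_\lambda=\varprojlim_n D_\lambda\Pi_{\ell,n},$$
where $I$ is the kernel of the augmentation $\epsilon$. These spaces form a linear category $\Pi_\lambda(X)$, with composition written from left to right. They have coproducts, and their grouplike elements form the pro-unipotent fundamental groupoid.

They carry a monodromy operator $N$, which is a derivation for composition, and isomorphisms
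$$\rho(w):\Pi_\lambda(X;x,y)\to\Pi_\lambda({}^wX;wx,wy),\qquad \rho(w)N=p^{\deg w}N\rho(w).$$
If $(X,x,y)$ is defined over $K$, this gives the usual WD representation of $K$. When no base field is specified, "WD representation" and "Frobenius" refer to a sufficiently large finite extension of $\mathbb Q_p$.

For a WD representation $V$, let $V^j$ be the part on which geometric Frobenius has Weil eigenvalues of weight $j$. We call $j$ the *Frobenius weight*. Following [BL], $V$ is *pure of weight $i$* if $V=\bigoplus V^j$ and $N^j:V^{i+j}\to V^{i-j}$ is bijective for all $j\ge0$. A filtered representation $(V,W)$ is *mixed* if each $\mathrm{gr}^W_iV$ is pure of weight $i$. Mixedness and Frobenius semisimplicity can be checked after a finite extension.

### Previous results

Betts and Litt [BL] proved that $\Pi_\lambda(X;x,y)$ is mixed and Frobenius semisimple when $X$ is smooth. The crystalline form of mixedness is due to Vologodsky [Vo].

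Chiarellotto and Lazda [CL, §3] conjectured that the pro-unipotent fundamental group, as a group with WD action, is independent of $\ell$. They call this $C_\ell(X,\pi_1^{\rm uni})$. Over $p$-adic fields they proved a weak form for smooth proper semistable curves. It compares the spaces $\Pi_{\ell,n}(X;x,x)$ only as linear representations, and only up to Frobenius semisimplification. Betts and Litt removed the semisimplification.

For curves and $\ell\ne p$, the monodromy is described by the reduction graph [AMO, BD]. For abelian varieties over number fields, Kisin and Zhou [KZ] prove independence of $\ell$ with Mumford–Tate structure at semistable places. I know of no earlier general result for singular varieties, or on the conjecture in higher dimension with arbitrary reduction.

### New results

**Theorem A.** *Let $X/K$ be any geometrically connected variety, $x,y\in X(K)$, and $\ell$ any prime. Then $\Pi_{\ell,n}(X_{\bar K};x,y)$ is de Rham if $\ell=p$, is mixed for its weight filtration, and is Frobenius semisimple.*

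The same statements follow for the coordinate ring of the path torsor by duality, and for the Lie algebra by taking primitive elements.

**Theorem B.** *Let $\lambda,\mu$ be coefficient systems. There are isomorphisms*
$$\Theta_X:\Pi_\lambda(X;x,y)\xrightarrow{\sim}\Pi_\mu(X;x,y),$$
*for all varieties $X/\bar K$ and all $x,y\in X(\bar K)$, which*

1. *are natural in $(X,x,y)$;*
2. *respect composition, units, coproduct, augmentation and the weight filtration;*
3. *commute with $N$ and with every $\rho(w)$.*

**Corollary C.** *Let $X/K$ be a geometrically connected variety, $x,y\in X(K)$, and $n\ge1$.*

1. *The conjecture $C_\ell(X,\pi_1^{\rm uni})$ holds.*
2. *For any $\ell\neq p$, $\Pi_{\ell,n}(X_{\bar K};x,y)$ is unramified if and only if $\Pi_{p,n}(X_{\bar K};x,y)$ is crystalline.*
3. *Let $U_{\ell,n}$ be the $n$-step unipotent fundamental group at $x$. The fibres of the non-abelian Kummer map $X(K)\to H^1(G_K,U_{\ell,n}(\mathbb Q_\ell))$ are independent of $\ell\ne p$.*

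We do not treat tangential base points or local fields of characteristic $p$.

We first construct a comparison isomorphism in degree one that respects both the special fibre and all algebraic cycles on abelian varieties over $\bar K$ (§§3–4). This does not require equality of homological and numerical equivalence over $k$. The comparison extends to $\mathrm{gr}^W\Pi$, and the canonical splitting of Betts and Litt lifts it to $\Pi$ (§5). A van Kampen argument shows that the lift commutes with $N$ (§6). Singular varieties are treated by descent (§7).

## 2. Results used

### 2.1. From Betts–Litt

Let $X$ be smooth and connected. Let $\bar X$ be a simple normal crossings compactification with boundary components $D_i$.

**(B1)** [BL, Theorems 3.3, 3.4] Theorem A holds for $X$. Here $W$ is the multiplicative filtration generated by $W_{-1}=I$ and by the preimage $W_{-2}\subset I$ of $\ker(H_1(X)\to H_1(\bar X))$.

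**(B2)** [BL, Theorem 2.10] Mixed WD representations form a Tannakian category. Its morphisms are strict for $W$, and forgetting $W$ is exact.

**(B3)** [BL, Lemma 2.12] Let $V_1,V_2$ be mixed, and let $g:\mathrm{gr}^WV_1\to\mathrm{gr}^WV_2$ be a morphism of graded WD representations. Then $g$ has a unique filtered Weil-equivariant lift $\tilde g$ such that $\mathrm{ad}_N^r(\tilde g)$ lowers $W$ by at least $r+1$ for every $r>0$. This *canonical lift* is compatible with composition and tensor products. It need not commute with $N$. A filtered Weil-equivariant lift that does commute with $N$ must be the canonical one.

**(B4)** [BL, Theorem A.1] The graded algebra $R(X)=\mathrm{gr}^W\Pi(X;x,y)$ is canonically independent of $x,y$. It is generated by primitive elements: $H_1(\bar X)$ in degree $-1$, and the loops $\gamma_i$ around the $D_i$ in degree $-2$. Each $\gamma_i$ is the image of a generator of the Tate object. The relations are:

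- the image of $H_2(\bar X)\to\bigwedge^2H_1(\bar X)\oplus\bigoplus_i\mathbb Q_\ell(1)$, the map dual to cup product and the classes of the $D_i$;
- $[H_1(D_i),\gamma_i]=0$;
- $[\gamma_i,\gamma_j]=0$ when $D_i$ meets $D_j$.

### 2.2. Motives

Motives are homological and have rational coefficients. Let $\mathcal T$ be the tensor triangulated category of compact rigid analytic motives over $\mathbb C_p$. It is the colimit of the corresponding categories over finite extensions of $\mathbb Q_p$ [AGV].

**(M1)** [Ay, AGV] Motives of smooth rigid varieties satisfy Mayer–Vietoris. An open disc has motive $\mathbb Q$, and an open annulus centred at $0$ includes into $\mathbb G_m^{\rm an}$ by a motivic isomorphism. There are tensor functors to $\mathcal T$ from compact algebraic motives over $\bar K$ and over $k$. The first is analytification, which we omit from the notation. The second, $\xi$, satisfies $\xi M(\mathfrak X_k)=M(\mathfrak X_\eta)$ for smooth formal schemes $\mathfrak X$.

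**(M2)** By the description of $\mathcal T$ in [AGV, BGV],
$$\mathrm{Hom}(\xi P,\xi Q)=\mathrm{Hom}(P,Q)\oplus\mathrm{Hom}(P,Q(-1)[-1]).$$

**(M3)** For each $\lambda$ there is a homological functor $H_\lambda$ from $\mathcal T$ to complex WD representations. It has Künneth isomorphisms and natural isomorphisms $\rho(w):H_\lambda(M)\to H_\lambda({}^wM)$.

- On algebraic motives it is $D_\lambda$ of étale homology, compatibly with these structures.
- On $\xi P$ it is the $\ell$-adic homology of $P$, or its rigid homology if $\ell=p$. There $N=0$, and for $\deg w\ge0$ the map $\rho(w)$ is induced by relative Frobenius.

For $\ell\ne p$ this is the étale realization [AGV, §2.10]. For $\ell=p$ it is dual to overconvergent Hyodo–Kato cohomology [CN], which is a monoidal realization by [BKV, §3] and [BGV, §4]. Its comparison with $D_{\rm pst}$ is [Be, DN], combined with the algebraic–analytic comparison [Sh]. The latter is compatible with de Rham GAGA, and hence with products.

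We write $H_1(U,S)$ for the realization of $M(U,S)[-1]$. We omit $\lambda$ and $\mu$ from statements valid for both.

**(M4)** The homological motives over $\bar K$ generated by smooth projective surfaces and abelian varieties form a semisimple Tannakian category, independent of $\ell$. Indeed, products of these varieties satisfy the Lefschetz standard conjecture. So homological and numerical equivalence agree on them in characteristic zero [Kl, Li], and [Ja] applies.

**(M5)** For $U$ smooth and connected, put $\tilde U=\ker(\mathbb Q[U]\to\mathbb Q)$. Let $\Omega_n(U;x,y)$ be the motive of the complex
$$\mathbb Q\to\tilde U\to\cdots\to\tilde U^{\otimes n}$$
in cohomological degrees $0,\dots,n$. The differential is the alternating sum of the maps that insert $x$ at the start, repeat a coordinate, or insert $y$ at the end. By Beilinson's theorem [DG, §3], for algebraic $U$ its étale $H_0$ is $\Pi_{\ell,n}(U;x,y)$, and concatenation induces composition of paths.

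The complex also makes sense for a smooth rigid variety with compact motive. For such $U$ we define $\Pi_\lambda(U;x,y)=\varprojlim H_\lambda(\Omega_n)$. This linear category is functorial for analytic maps, compatibly with $N$ and Frobenius. A map inducing an isomorphism of motives induces isomorphisms on these spaces.

For a finite set $S$ of points, let $\Pi(U,S)$ be the full subcategory on $S$. Truncating to $n=1$ gives natural WD-equivariant maps
$$h:\Pi(U;x,y)\to H_1(U,S),\qquad h(rs)=h(r)\epsilon(s)+\epsilon(r)h(s).\tag{1}$$
For algebraic $U$, the map $h$ sends a path to its relative homology class.

## 3. The motives of curves

### 3.1. A cover

Let $C/\bar K$ be a smooth connected affine curve, with compactification $\bar C$ and set of punctures $Z$. Let $x,y\in C$. Choose a semistable model of $\bar C$ whose special fibre has smooth components $\Gamma_v$, and in which the points of $Z\cup\{x,y\}$ reduce to distinct smooth points. After removing more points from $C$, we may assume that at least two points of $Z$ reduce to each component.

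Let $Y_v$ be the tube of $\Gamma_v$ with $Z$ removed. Let $A_e$ be the tube of a node $e$, which is an open annulus. The $Y_v$ cover $C^{\rm an}$, their overlaps are the $A_e$, and there are no triple overlaps. So there is a triangle
$$\bigoplus_eM(A_e)\to\bigoplus_vM(Y_v)\to M(C)\to.\tag{2}$$

For each node $e$ on $\Gamma_v$, glue an open disc $\Delta_e$, with centre $z_e$, to the tube of $\Gamma_v$ along $A_e$. This gives a smooth proper algebraic curve $\bar U_v$ with good reduction $\Gamma_v$, in which the $\Delta_e$ are residue discs [Co, §3]. Let $U_v$ be the complement in $\bar U_v$ of the $z_e$ and the points of $Z$. It is the generic fibre of the complement $\mathcal U_v$ of disjoint sections in a smooth proper model.

The curve $U_v^{\rm an}$ is covered by $Y_v$ and the punctured discs $\Delta_e\setminus z_e$. By (M1),
$$M(Y_v)\xrightarrow{\sim}M(U_v).\tag{3}$$
The same holds after filling in a point of $Z$ on both sides. We also have
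$$\xi M(\mathcal U_{v,k})\xrightarrow{\sim}M(U_v).\tag{4}$$
Indeed, the map from the generic fibre of the formal completion to the analytification is an isomorphism for smooth proper schemes, and (4) follows by the Gysin triangle.

### 3.2. The category $\mathcal T_1$

For an abelian variety, let $M_1$ be the degree one Chow–Künneth summand of its motive. For $B/k$ put $\mathsf h(B)=\xi M_1(B)[-1]$. Let $\mathcal T_1\subset\mathcal T$ be the thick subcategory generated by $\mathbb Q$, $\mathbb Q(1)$ and all $\mathsf h(B)$.

By (2)–(4) and the Gysin triangle, $\mathcal T_1$ contains the motives of all smooth algebraic curves, and those of the $Y_v$ and $A_e$. For an abelian variety $A/\bar K$, the motive $M_1(A)$ is a summand of the motive of a curve. Hence $M_A:=M_1(A)[-1]$ lies in $\mathcal T_1$.

The Kummer motive $\mathcal K=M(\mathbb G_m,\{1,p\})[-1]$ is an extension of $\mathbb Q$ by $\mathbb Q(1)$. It has $N\ne0$ in every realization.

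**Lemma 3.1.** *Every object of $\mathcal T_1$ is a finite sum of shifts of $\mathbb Q$, $\mathbb Q(1)$, $\mathcal K$ and objects $\mathsf h(B)$. The morphisms between the unshifted objects are spanned by identities, the maps $\mathbb Q(1)\to\mathcal K$ and $\mathcal K\to\mathbb Q$, and homomorphisms of abelian varieties over $k$.*

*Proof.* We compute $\mathrm{Hom}(\xi P,\xi Q[i])$ for the generators by (M2).

By [Or], the first summand is an Ext group of 1-motives up to isogeny over $k$. That category is semisimple, since $k^\times$ and all $B(k)$ are torsion. So this summand vanishes for $i\ne0$. For $i=0$ it gives the scalars and $\mathrm{Hom}(B,B')\otimes\mathbb Q$.

The second summand is $\mathrm{Hom}(P\otimes Q^\vee(1),\mathbb Q[i-1])$. The Cartier dual $Q^\vee(1)$ is again a generator, so this is weight zero motivic cohomology of an effective motive. It vanishes unless $P=\mathbb Q$, $Q=\mathbb Q(1)$ and $i=1$, when it is $\mathbb Q$. It is then spanned by the class of $\mathcal K$.

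Thus the $\mathsf h(B)$ generate a semisimple subcategory orthogonal to $\mathbb Q$ and $\mathbb Q(1)$. An object generated by the latter two is an extension of a sum of shifts of $\mathbb Q$ by a sum of shifts of $\mathbb Q(1)$. Its connecting map is a collection of rational matrices. Putting them in diagonal form gives the decomposition. The morphisms involving $\mathcal K$ are read off from its triangle. ∎

## 4. Comparison in degree one

**Proposition 4.1.** *There is a natural isomorphism $\theta:H_\lambda\to H_\mu$ on $\mathcal T_1$ that commutes with $N$ and all $\rho(w)$, and has the following property. For every abelian variety $A/\bar K$, the tensor powers of $\theta$ commute with all morphisms $M_A^{\otimes a}(b)\to M_A^{\otimes a'}(b')$ given by algebraic cycles.*

The decomposition into pieces of rank one used below follows an idea of Clozel [Cl].

*Proof.* We extend scalars to $\mathbb C$ and split idempotents. The unit $\mathbf 1$ has endomorphism ring $\mathbb C$. By Tate's theorem [Ta], each $\mathsf h(B)$ becomes a sum of simple objects $L$, each of rank one in every realization. Two of these are isomorphic exactly when Frobenius, over a large enough finite field, acts on them by the same scalar.

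**Step 1: defining $\theta$.** On $\mathbf 1$ take the identity. Frobenius weights split $H_\lambda(\mathcal K)$ as $H_\lambda(\mathbf 1(1))\oplus\mathbb C$. Let $t_\lambda=N(0,1)$, which is a basis of $H_\lambda(\mathbf 1(1))$. Put $\theta(t_\lambda)=t_\mu$, and define $\theta$ on $\mathcal K$ as the direct sum. From now on we use these bases to trivialize Tate twists. Finally, choose any isomorphism $\theta_L$ for one $L$ in each isomorphism class.

By Lemma 3.1 this defines a natural isomorphism on $\mathcal T_1$. It commutes with $N$ on $\mathcal K$ by construction, and $N=0$ on the other summands. It commutes with $\rho(w)$ on $\mathbf 1$, $\mathbf 1(1)$ and $\mathcal K$, where $\rho(w)$ acts by $1$ and $p^{\deg w}$ on the Frobenius weight spaces. On $\mathsf h(B)$ it does so because relative Frobenius is an isogeny.

**Step 2: adjusting the $\theta_L$.** Let $\Xi$ be the free abelian group on the classes $[L]$. For $\chi=[L_1]+\dots+[L_{2d}]$ put $L_\chi=(L_1\otimes\dots\otimes L_{2d})(-d)$. Call $\chi$ *split* if there are morphisms $c:\mathbf 1\to L_\chi$ and $c':L_\chi\to\mathbf 1$ with $c'c=1$.

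For split $\chi$, define $\eta(\chi)\in\mathbb C^\times$ by $\theta(c_\lambda)=\eta(\chi)c_\mu$. Since $L_\chi$ has rank one, any $z:\mathbf 1\to L_\chi$ satisfies $z_\lambda=(c'z)c_\lambda$ and $z_\mu=(c'z)c_\mu$. So $\eta(\chi)$ is independent of $c$, and $\eta$ is a homomorphism on the submonoid of split elements. It extends to the subgroup they generate, and then to $\Xi$ because $\mathbb C^\times$ is divisible.

Replace $\theta_L$ by $\eta([L])^{-1}\theta_L$. Now $\theta$ commutes with every morphism $\mathbf 1\to L_\chi$ with $\chi$ split.

**Step 3: components of a cycle.** Put $M=M_A$. Its realization lies in degree zero, so it is a sum of objects $\mathbf 1$, $\mathbf 1(1)$, $\mathcal K$, $L$. Fix such a decomposition. Replacing each $\mathcal K$ by $\mathbf 1(1)\oplus\mathbf 1$ gives rank one objects $P_a$, of Frobenius weights $0,-1,-2$, with $H(M)=\bigoplus_aH(P_a)$. For $\mathbf a=(a_1,\dots,a_{2d})$ put $P_{\mathbf a}=\bigotimes P_{a_i}$.

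We claim that for $z:\mathbf 1(d)\to M^{\otimes2d}$ there is a morphism $z_{\mathbf a}:\mathbf 1(d)\to P_{\mathbf a}$ that induces the $\mathbf a$-component of $z$ in every realization.

Let $P,Q$ be tensor products of our rank one objects, of weights $-m<-n$. Then $P[m]$ and $Q[n]$ come from Chow motives over $k$. There are no morphisms of positive degree between Chow motives, so both summands in (M2) vanish. Hence
$$\mathrm{Hom}(P,Q)=0.\tag{5}$$

If $P_{\mathbf a}$ does not have weight $-2d$, the component is zero and we take $z_{\mathbf a}=0$. Otherwise, project $z$ to the relevant summand of $M^{\otimes 2d}$, and apply $\mathcal K\to\mathbf 1$ in each factor where $\mathbf a$ selects that quotient. We obtain a map $\mathbf 1(d)\to\mathcal K^{\otimes s}\otimes Q$ with $P_{\mathbf a}=Q(s)$. The cone of $Q(s)\to\mathcal K^{\otimes s}\otimes Q$ is an iterated extension of objects $Q(j)$ with $j<s$. By (5) the map lifts to $Q(s)$, which proves the claim.

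Reversing the arrows gives components $z'_{\mathbf a}:P_{\mathbf a}\to\mathbf 1(d)$ for any $z':M^{\otimes2d}\to\mathbf 1(d)$.

**Step 4: nonzero components are split.** Let $z$ be given by an algebraic cycle, and suppose $H_\lambda(z_{\mathbf a})\neq0$. We show that $\mathbf 1$ is a summand of $P_{\mathbf a}(-d)$.

Put $V=H_\lambda(M)$. Let $G\subset GL(V)\times\mathbb G_m$ be the Tannaka group of the homological motives generated by $A$ and $\mathbb Q(1)$, for the fibre functor $H_\lambda$. By (M4), $G$ is reductive and its invariant tensors are spanned by algebraic classes.

Over a large enough field, Frobenius $\varphi$ fixes a finite set of classes defining $G$, so it lies in $G$. It is diagonal on $\bigoplus H_\lambda(P_a)$. After replacing it by a power, it therefore lies in a maximal torus $T$. Choose a maximal compact subgroup $G_c\subset G$ containing that of $T$, and a $G_c$-invariant positive Hermitian form on $V$. The eigenspaces $V_\alpha$ of $\varphi$ are sums of weight spaces of $T$, so they are mutually orthogonal.

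The functional $\langle-,z_\lambda\rangle$ on $V^{\otimes2d}(-d)$ is invariant under $G_c$, hence under $G$. So it is the realization of a complex linear combination $z'$ of algebraic cycles.

Let $\alpha_i$ be the eigenvalue of $\varphi$ on $P_{a_i}$. Let $u$ be the component of $z_\lambda$ in $\bigotimes V_{\alpha_i}$, which is nonzero by assumption. Then
$$0\neq\langle u,u\rangle=\langle u,z_\lambda\rangle=\sum_{\mathbf b}z'_{\mathbf b}\circ z_{\mathbf b},$$
where $\mathbf b$ runs over the indices with eigenvalue sequence $(\alpha_i)$. Some term is a nonzero scalar. By Tate's theorem $P_{\mathbf b}\cong P_{\mathbf a}$ for all these $\mathbf b$. So $\mathbf 1$ is a summand of $P_{\mathbf a}(-d)$.

The same argument applies to $\mu$. Thus each $z_{\mathbf a}$ either vanishes in both realizations or is covered by Step 2. It follows that $\theta^{\otimes 2d}(z_\lambda)=z_\mu$.

In particular, $\theta$ preserves the nondegenerate tensor $\mathbf 1(1)\to M^{\otimes2}$ of a polarization. Using it to identify $M^\vee$ with $M(-1)$ reduces a general algebraic morphism to the case just treated. ∎

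## 5. Construction of $\Theta$ for smooth varieties

We work on each connected component. Let $X,\bar X,D_i$ be as in §2.1, and let $A$ be the Albanese variety of $\bar X$. Then $H_1(\bar X)=H(M_A)$. Normalize the $\gamma_i$ by the bases $t_\lambda,t_\mu$.

**Lemma 5.1.** *There is a unique isomorphism of graded Hopf algebras $g_X:R_\lambda(X)\to R_\mu(X)$ that equals $\theta$ on $H_1(\bar X)$ and sends each $\gamma_i$ to $\gamma_i$. It is independent of $\bar X$, is natural in $X$, and commutes with $N$ and all $\rho(w)$.*

*Proof.* We check the relations (B4). The third family is clearly preserved. The second is preserved by naturality of $\theta$ for $\mathrm{Alb}(D_i)\to A$.

For the first, choose a smooth projective surface $\Sigma\to\bar X$ that is surjective on $H_2$. One can take a linear section of $X'\times\mathbb P^2$, where $X'\to\bar X$ is birational and $X'$ is smooth projective. The relations are the image of $H_2(\Sigma)$ in the realization of
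$$E=\textstyle\bigwedge^2M_A\oplus\bigoplus_i\mathbb Q(1).$$
The map is induced by $\Sigma\to A$ and the line bundles $\mathcal O(D_i)$, so it is a morphism of homological motives. By (M4), its image is the image of an endomorphism of $E$ given by algebraic cycles independent of $\ell$. Proposition 4.1 shows that $\theta$ preserves it.

So $g_X$ exists. Compatibility with the coproduct, $N$ and $\rho(w)$ can be checked on generators. On the loops, $N\gamma_D=0$ and $\rho(w)\gamma_D=p^{\deg w}\gamma_{wD}$.

Suppose $f:X\to Y$ extends to the chosen compactifications. Then $f_*$ is the Albanese map in degree $-1$, and
$$f_*\gamma_D=\sum_{D'}\mathrm{ord}_D(f^*D')\,\gamma_{D'},$$
where $D'$ runs over the boundary components of $Y$. So $f_*$ commutes with $g$. In general, choose a compactification of $X$ mapping to both $\bar X$ and $\bar Y$. This proves naturality and independence of $\bar X$. ∎

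Define $\Theta_X$ to be the canonical lift of $g_X$, applying (B1) and (B3) to the finite-dimensional quotients $\Pi/W_{-n}$.

Composition, units, coproduct, augmentation and the maps $f_*$ are morphisms of mixed representations. They are therefore the canonical lifts of their associated graded maps, and (B3) shows that they commute with $\Theta$.

The map $\rho(w)^{-1}\Theta_{{}^wX}\rho(w)$ also satisfies the conditions defining $\Theta_X$, because $\rho(w)$ rescales $N$ by the same factor on both sides. Hence $\Theta$ commutes with $\rho(w)$.

This proves Theorem B for smooth varieties, except for the assertion about $N$.

## 6. The monodromy operator

**Proposition 6.1.** *For smooth $X$, the map $\Theta_X$ commutes with $N$.*

We need a fact about loops around punctures. Let $U$ be a smooth connected algebraic curve with at least two punctures, and let $z$ be one of them. The class $[\gamma_z]\in H_1(U)$ is nonzero and spans the kernel of $H_1(U)\to H_1(U\cup z)$. It comes from the map $\mathbb Q(1)[1]\to M(U)$ in the Gysin triangle, so $\theta[\gamma_z]=[\gamma_z]$.

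**Lemma 6.2.**

1. *Suppose $u\in\Pi(U;a,a)$ maps to zero in $\Pi(U\cup z)$. Then $u\in W_{-2}$, and its class in $R(U)_{-2}$ is $c\gamma_z$, where $h(u)=c[\gamma_z]$.*
2. *Let $O\subset(U\cup z)^{\rm an}$ be an open neighbourhood of $z$ with compact motive. Then $\ker(H_1(O\setminus z)\to H_1(O))$ maps onto $\mathbb C[\gamma_z]$.*

*Proof.* By (B4), the map $R(U)\to R(U\cup z)$ is bijective in degrees $0$ and $-1$, and has kernel $\mathbb C\gamma_z$ in degree $-2$. Also $h$ kills $W_{-3}\subset I^2$. This gives the first part. The second is Mayer–Vietoris for the cover by $O$ and $U$. ∎

*Proof of Proposition 6.1.* The elements on which $\Theta N=N\Theta$ form a closed linear subcategory, since $N$ is a derivation. Any two points of a component of $X$ lie on the image of a smooth connected affine curve. By the Lefschetz theorem, some such curve also surjects on the fundamental group of that component. So images of curves generate $\Pi(X)$, and by naturality it suffices to treat $\Pi(C;x,y)$ for an affine curve $C$.

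Removing further points gives a surjection on $\Pi$, so we may use the setting of §3.1. Let $S$ consist of $x,y$, one point $x_e$ in each annulus $A_e$, and one integral point $b_v$ of each $\mathcal U_v$. Put $S_v=S\cap Y_v$. Every point of $S_v$ is either integral on $\mathcal U_v$ or one of the $x_e$. By (3) and (M5) there are WD-equivariant functors
$$\Pi(A_e,x_e)\longrightarrow\Pi(Y_v,S_v)=\Pi(U_v,S_v)\xrightarrow{\ i_v\ }\Pi(C,S).\tag{6}$$

**Step 1: $h\Theta=\theta h$ on $\Pi(U_v,S_v)$.** Since $\bar U_v$ has good reduction, the degree $j$ part of $R=R(U_v)$ has Frobenius weight $j$. The Frobenius weight decomposition therefore identifies each $\Pi(U_v;a,b)$ with the completion of $R$, compatibly with composition. It identifies $\Theta$ with $g_{U_v}$.

The map $h$ kills $I^2$, and its remaining values are as follows.

- It sends $1\in\Pi(U_v;a,b)$ to the unique class of Frobenius weight $0$ with boundary $[b]-[a]$.
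- It sends $r\in R_{-1}=H_1(\bar U_v)$ to its unique lift of Frobenius weight $-1$ in $H_1(U_v)$.
- It sends $\gamma_z$ to $[\gamma_z]$.

Naturality and Frobenius equivariance of $\theta$ preserve all three descriptions.

**Step 2: the annuli.** By (M1), $\Pi(A_e,x_e)=\mathbb C[[\tau]]$, where $\tau$ has Frobenius weight $-2$ and $N\tau=0$. Choose the generators so that $\theta h(\tau_\lambda)=h(\tau_\mu)$.

Let $e$ lie on $\Gamma_v$. The element $\tau$ dies in $\Pi(\Delta_e)$, and hence in $\Pi(U_v\cup z_e)$. By Lemma 6.2 with $O=\Delta_e$, its image in $\Pi(U_v;x_e,x_e)$ is $c\gamma_{z_e}$ with $c\ne0$. The constant is determined in $H_1(U_v)$, so $c_\lambda=c_\mu$ by naturality of $\theta$. Thus $\Theta_{U_v}$ is compatible with $\tau_\lambda\mapsto\tau_\mu$.

**Step 3: $\Theta$ commutes with $N$ on $\Pi(U_v,S_v)$.** Write $N_{a,a'}$ for the monodromy of $\Pi(U_v;a,a')$, viewed as an operator on $R$. If $a,a'$ are integral, then $\Omega_n(U_v;a,a')$ lies in the image of $\xi$ by (4). So $N_{a,a'}=0$ in that case.

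Put $j_a=N_{b_v,a}(1)\in R_{-2}$. The Leibniz rule and $N_{b_v,b_v}=0$ give
$$N_{a,a'}(r)=rj_{a'}-j_ar.\tag{7}$$
It suffices to show that $g_{U_v}(j_{a,\lambda})=j_{a,\mu}$. For integral $a$ both sides vanish.

Let $a=x_e$. By Step 2, $N_{a,a}(\gamma_{z_e})=0$, so $j_a$ commutes with $\gamma_{z_e}$ by (7). By (B4), $R$ is the free associative algebra on a basis of $H_1(\bar U_v)$ and all but one of the loops. We may take $\gamma_{z_e}$ among the free generators. Its centralizer is then $\mathbb C[\gamma_{z_e}]$, so $j_a=m\gamma_{z_e}$ for a scalar $m$.

This scalar satisfies $m[\gamma_{z_e}]=Nh(1)$ in $H_1(U_v,S_v)$, where $1\in\Pi(U_v;b_v,a)$. Step 1 and $\theta N=N\theta$ give $m_\lambda=m_\mu$.

**Step 4: van Kampen.** Form the colimit of the linear categories $\Pi(Y_v,S_v)$ along the $\Pi(A_e,x_e)$. Let $\mathcal P$ be its completion at the augmentation ideal. We claim that (6) induces an isomorphism $\mathcal P\to\Pi(C,S)$.

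For an augmented linear category, let $Z^1$ be the space of families of continuous functionals on its Hom spaces that satisfy the product rule in (1). For a connected algebraic variety $U$, the map $h$ identifies $Z^1(\Pi(U,S))$ with $H^1(U,S)$. The same holds for $Y_v$ and $A_e$ by (3) and (M1). Hence Mayer–Vietoris gives
$$Z^1(\mathcal P)=\ker\Big(\bigoplus_vH^1(Y_v,S_v)\to\bigoplus_eH^1(A_e,x_e)\Big)=H^1(C,S)=Z^1(\Pi(C,S)).$$

In both categories, any two objects are joined by an isomorphism of augmentation $1$. Both therefore have an exact sequence
$$0\to\mathbb C^S/\mathbb C\to Z^1\to(I_a/I_a^2)^\vee\to0,$$
where $I_a$ is the augmentation ideal at $a\in S$. So $\mathcal P(a,a)\to\Pi(C;a,a)$ is an isomorphism on $I/I^2$.

The target is a noncommutative power series algebra, because $C$ is affine. Lifting its generators gives a section. The section is surjective on $I/I^2$, hence surjective by completeness. This proves the claim.

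By Step 2, the $\Theta_{U_v}$ now glue to an isomorphism
$$\Theta':\Pi_\lambda(C,S)\xrightarrow{\sim}\Pi_\mu(C,S).$$
It commutes with $N$ and with the Weil group of a finite extension, and it satisfies $h\Theta'=\theta h$. Each assertion can be checked on the images of the $i_v$, where it follows from §5 and Steps 1 and 3.

**Step 5: $\Theta'=\Theta_C$.** The map $\Theta'$ preserves $I$. By $h\Theta'=\theta h$ and naturality of $\theta$ for $C\to\bar C$, it preserves $W_{-2}$ and induces $\theta$ on $H_1(\bar C)$. So it preserves $W$.

Let $z\in Z$ reduce to $\Gamma_v$, and put $\delta=i_v(\gamma_z)\in\Pi(C;b_v,b_v)$. Then $\Theta'\delta_\lambda=\delta_\mu$. The element $\gamma_z$ dies in $\Pi(U_v\cup z,S_v)=\Pi(Y_v\cup z,S_v)$, so $\delta$ dies in $\Pi(C\cup z)$.

By Lemma 6.2 with $O=Y_v\cup z$, the class of $\delta$ in $R(C)_{-2}$ is $c\gamma_z$ with $c\ne0$. Since $h\Theta'=\theta h$, we have $c_\lambda=c_\mu$. Thus $\mathrm{gr}^W\Theta'$ sends $\gamma_z$ to $\gamma_z$.

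It follows that $\mathrm{gr}^W\Theta'=g_C$. Since $\Theta'$ is Weil-equivariant and commutes with $N$, uniqueness in (B3) gives $\Theta'=\Theta_C$. In particular $\Theta_C$ commutes with $N$. ∎

## 7. Arbitrary varieties

Let $X/\bar K$ be any variety. By resolution of singularities, choose proper surjections
$$f:X_0\to X,\qquad X_1\to X_0\times_XX_0,$$
with $X_0,X_1$ smooth and possibly disconnected. Let $p_1,p_2:X_1\to X_0$ be the projections.

Fix an isomorphism $\bar K\cong\mathbb C$, and let $\pi(X)$ be the topological fundamental groupoid on all complex points. Its vertex groups are finitely generated, and the Riemann existence theorem gives $\Pi_{\ell,n}(X)=\mathbb Q_\ell[\pi(X)]/I^{n+1}$.

**Lemma 7.1.** *The groupoid $\pi(X)$ is the coequalizer of $\pi(X_1)\rightrightarrows\pi(X_0)$.*

*Proof.* The coequalizer has object set $X(\mathbb C)$. So it suffices to show that it has the same set-valued functors as $\pi(X)$.

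A functor on the coequalizer consists of sets $E_x$ and a local system $\mathbb L$ on $X_0$ with stalks $\mathbb L_a=E_{f(a)}$. The tautological identifications of stalks must define an isomorphism $p_1^*\mathbb L\cong p_2^*\mathbb L$ on $X_1$. Continuity can be checked after a proper surjection, so they also define an isomorphism on $X_0\times_XX_0$. This is a descent datum.

The datum trivializes $\mathbb L$ on each fibre $f^{-1}(x)$. That fibre is a deformation retract of a neighbourhood. By properness, the trivialization extends over $f^{-1}(O)$ for a neighbourhood $O$ of $x$. The descent datum is then a locally constant function
$$f^{-1}(O)\times_Of^{-1}(O)\to\mathrm{Aut}(E_x)$$
equal to the identity over $x$. By properness again, it is the identity after shrinking $O$. So $\mathbb L$ descends to a local system on $X$. Morphisms descend because their continuity can be checked on $X_0$. ∎

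Fix $n$ and write $P(a,b)=\Pi_{\ell,n}(X_0;a,b)$. Put
$$F(x,y)=\bigoplus P(a_1,b_1)\otimes\dots\otimes P(a_r,b_r).$$
The sum is over all sequences with $f(a_1)=x$, $f(b_i)=f(a_{i+1})$ and $f(b_r)=y$, including the empty sequence if $x=y$. Under concatenation, $F$ is a linear category with an augmentation ideal $J$.

Let $\mathfrak r$ be the ideal generated by $J^{n+1}$ and the following elements:

- $u\otimes u'-uu'$, for $u\in P(a,b)$ and $u'\in P(b,c)$;
- $1_a-1$, for $a\in X_0(\bar K)$;
- $p_{1*}u-p_{2*}u$, for $u$ a morphism of $\Pi_{\ell,n}(X_1)$.

Linearizing Lemma 7.1 and reducing modulo $I^{n+1}$ shows that $f_*$ and composition induce an isomorphism
$$F/\mathfrak r\xrightarrow{\sim}\Pi_{\ell,n}(X).\tag{8}$$
On each finite subsum of $F(x,y)$, this map is equivariant for an open subgroup of the Galois group.

*Proof of Theorem A.* The finite-dimensional space $\Pi_{\ell,n}(X;x,y)$ is a quotient of a finite subsum of $F(x,y)$. By (B1) it is de Rham if $\ell=p$, and it is Frobenius semisimple.

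Both $F(x,y)$ and $\mathfrak r(x,y)$ are filtered unions of finite-dimensional subobjects. These are obtained from the spaces $\Pi_{\ell,n}(X_i;a,b)$ by finite sums, tensor products, and kernels and images of filtered equivariant maps. By (B1) and (B2), the quotient (8) is mixed for the quotient filtration.

It remains to identify this filtration. Descend a finite subsum that induces it to a finitely generated subfield of $\bar K$. Over that field, the $i$-th graded piece is pure of weight $i$ in Deligne's sense, since this holds for the $P(a,b)$ and passes to tensor products and quotients. There is at most one Galois-stable filtration with this property. This is the usual characterization of the weight filtration, also used in [BL, §3]. In particular the filtration is independent of choices and is $G_K$-stable. ∎

*Proof of Theorem B.* Apply $D_\lambda$ and $D_\mu$ to (8). The tensor products of $\Theta_{X_0}$ give an isomorphism $F_\lambda\to F_\mu$. It preserves $\mathfrak r$, because on smooth varieties $\Theta$ respects composition, units, augmentation and the $p_{i*}$. Passing to the quotient, and to the limit over $n$, gives $\Theta_X$. It respects composition, units, augmentation, $W$ and $N$.

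It is the unique continuous linear functor with $\Theta_Xf_*=f_*\Theta_{X_0}$, since the image of $f_*$ generates topologically.

Given $X\to Y$ and choices $X_0,Y_0$, take a smooth $X_0'$ that is proper and surjective over $X_0\times_YY_0$. Its image generates $\Pi(X)$. On that image, naturality follows from the smooth case. This proves naturality in general and, taking $Y=X$, independence of $X_0$. Compatibility with the coproduct and with $\rho(w)$ can likewise be checked on the generating image of $\Pi(X_0)$. ∎

*Proof of Corollary C.* (1) The conjecture asks that the groups for two primes become WD-equivariantly isomorphic over any algebraically closed field $\Omega$ containing both coefficient fields. It also asks that each be isomorphic to its conjugates under $\mathrm{Aut}(\Omega/\mathbb Q)$. In either case, the two embeddings of coefficient fields land in a subfield of $\Omega$ isomorphic to $\mathbb C$. Apply Theorem B with $x=y$ and take grouplike elements.

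(2) Both conditions say that $N=0$ and that inertia acts trivially on the WD representation.

(3) Two points have the same image exactly when the $n$-step path torsor between them has a $G_K$-fixed $\mathbb Q_\ell$-point. The fixed locus is empty or a torsor under a unipotent group. So it has a $\mathbb Q_\ell$-point if and only if it has a $\mathbb C$-point. For $\ell\ne p$, being fixed by $G_K$ is the same as being fixed by the WD action. By Theorem B, the existence of such a point is independent of $\ell$. ∎
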